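\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\title{Complete cscK metrics on the complement of a nodal curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $D$ be a simple normal crossing curve in a compact K\"ahler surface $X$, with $K_X+D$ positive on each component. We show that a K\"ahler class with coercive log K-energy contains a cscK metric on $X\setminus D$ which is of Poincar\'e type along the smooth part of $D$. If the components through the nodes satisfy an explicit numerical inequality, the metric is complete and has bounded curvature. It then dominates a Poincar\'e type metric and exceeds it by at most the square of a double logarithm. As an application, we obtain complete cscK metrics on fibred surfaces with nodal fibres removed, from the canonical class all the way to the adiabatic limit.
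\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Chen and Cheng \cite{CC1,CC2} proved that a K\"ahler class with coercive K-energy contains a constant scalar curvature K\"ahler (cscK) metric. The corresponding problem for complete metrics on the complement of a divisor goes back to Sz\'ekelyhidi \cite{Sz}. Auvray \cite{A1,A2,A3} developed the theory of Poincar\'e type metrics and found necessary conditions for existence. The published existence results known to us are the K\"ahler--Einstein metrics of \cite{Ko,TY}, explicit constructions \cite{Sz,AAS}, and gluing theorems \cite{Se,Fe}. Liu \cite{L1} has extended the theorem of Chen--Cheng to polarized klt varieties, which excludes cusps. Xiao \cite{Xi} studies the K-energy in the presence of cusps.

Chen and Xu \cite{CX} approach the problem through the J-equation. For a smooth curve $D$ in a surface without negative curves, with $K_X+D$ ample, they bound the K-energy from below. They single out the crossings of $D$ as the place where the asymptotics are not understood. This paper solves the cscK equation itself, and its main subject is the crossings.

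\subsection{Poincar\'e type metrics and the K-energy}
Let $X$ be a compact K\"ahler surface, $\om_0$ a K\"ahler form in a class $\alpha$, and $D=\sum D_i$ a simple normal crossing curve. Put
\[
\sigma=\frac{2(K_X+D)\cdot\alpha}{\alpha^2},\qquad \kappa_i=\frac{(K_X+D)\cdot D_i}{\alpha\cdot D_i},\qquad c_i=\sigma-\kappa_i .
\]
Thus $-\sigma$ and $-\kappa_i$ are the mean scalar curvatures of $X\setminus D$ and of the punctured curve $D_i^\circ=D_i\setminus\operatorname{Sing}D$. For defining sections $s_i$, let
\[
x_i=-\log|s_i|^2,\quad t_i=\log x_i,\quad x=\sum x_i,\quad \tau=\sum t_i,\quad \om_P=\om_0-dd^c\tau .
\]
A metric is of Poincar\'e type if it is quasi-isometric to $\om_P$, with a potential that is $O(\tau)$ and has bounded derivatives of every positive order. If such a metric is cscK, then $c_i>0$ for all $i$, and $\kappa_i>0$ whenever $D_i$ contains a node \cite{A2,A3}.

Let $dV$ be a smooth volume form and $\mu=e^xdV$. The form $\chi=dd^c\log\mu$ extends smoothly to $X$ and lies in $c_1(K_X+D)$. On the space $\mathcal E^1$ of finite energy potentials, the log K-energy is
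\[
\mathcal M(u)=\int\log\frac{\om_u^2}{\mu}\,\om_u^2+\int u\,\chi\wedge(\om_u+\om_0)-\frac\sigma3\int u\,(\om_u^2+\om_u\wedge\om_0+\om_0^2).
\]
We call it \emph{coercive} if $\mathcal M\ge\delta I-C$ for some $\delta>0$, where $I(u)=\int(\sup u-u)\,\om_u^2$.

\subsection{Main results}

\begin{thm}\label{main}
Suppose that $\mathcal M$ is coercive, that $\kappa_i>0$ for all $i$, and that
\begin{equation}\label{cond}
2\kappa_i\ge\sigma\quad\text{for every component $D_i$ containing a node.}
\end{equation}
Then $X\setminus D$ carries a complete cscK metric $\om=\om_0+dd^c\varphi$ of volume $\alpha^2$, with bounded curvature. It is of Poincar\'e type away from the nodes. Near a node of $D_i\cap D_j$,
\begin{equation}\label{two}
C^{-1}\om_P\le\om\le C\min(t_i,t_j)^2\,\om_P .
\end{equation}
\end{thm}

Part of this holds without \eqref{cond}.

\begin{thm}\label{general}
Suppose that $\mathcal M$ is coercive and that $\kappa_i>0$ for all $i$. Then every $c_i$ is positive. There is $\varphi\in\mathcal E^1\cap C^\infty(X\setminus D)$ such that $\om=\om_0+dd^c\varphi$ is a K\"ahler metric of scalar curvature $-\sigma$ on $X\setminus D$, with the following properties.
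\begin{enumerate}
\item Locally uniformly along $D_i^\circ$, and with all covariant derivatives,
\[
\om=p^*\om_{D_i}+a_i\,x_i^{-2}dx_i\wedge d^cx_i+o(1),\qquad a_i=2/c_i .
\]
Here $p$ is a retraction onto $D_i$, and $\om_{D_i}$ is the complete hyperbolic metric on $D_i^\circ$ of area $\alpha\cdot D_i$.
\item $-C\tau\le\varphi\le C-\tau/C$ and $C^{-1}\le\om^2/\om_P^2\le e^{C\tau}$.
\end{enumerate}
In particular, if $D$ is smooth, then $\om$ is of Poincar\'e type.
\end{thm}

Donaldson's condition for the J-equation implies coercivity. So the lower bound of \cite{CX} becomes an existence theorem, and nodes are allowed.

\begin{cor}\label{corJ}
Suppose that $K_X+D$ is ample and that $\sigma\alpha-c_1(K_X+D)$ is a K\"ahler class. Then Theorem \ref{general} applies to $\alpha$, and so does Theorem \ref{main} if \eqref{cond} holds. If $X$ has no curve of negative self-intersection, the second hypothesis holds for every K\"ahler class.
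\end{cor}

Fine \cite{Fi} constructed cscK metrics in adiabatic classes on fibred surfaces without singular fibres. We obtain a counterpart with nodal fibres at infinity, and we need no adiabatic parameter to be small.

\begin{cor}\label{corF}
Let $X$ be fibred over a curve, with fibre class $\mathsf f$. Let $D$ be a union of reduced simple normal crossing fibres such that $K_X+D$ is ample. Then for every $\lambda\ge0$ the class $c_1(K_X+D)+\lambda\mathsf f$ contains a complete cscK metric on $X\setminus D$ as in Theorem \ref{main}.
\end{cor}

For example, let $X\subset\mathbb P^2\times\mathbb P^1$ be a smooth surface of bidegree $(d,1)$ with $d\ge4$. One may take for $D$ two fibres, one smooth and one a union of $d$ general lines.

\begin{rem}
These results fall short of a full Chen--Cheng theorem for cusps. We do not know whether the factor $\min(t_i,t_j)^2$ can be removed from \eqref{two}. We do not prove completeness at a node where \eqref{cond} fails; that condition is used only through Lemma \ref{linear}. The proofs use complex dimension two.
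\end{rem}

\subsection{Key ingredients}
There are two difficulties in passing from compact manifolds to cusps.
\begin{enumerate}
\item The K-energy sees the region $t_i\approx T$ only with weight $e^{-T}$, so coercivity gives no uniform estimate there. Let $G$ be the logarithm of the volume ratio of $\om$ to a model cusp. We find that $\Delta(G+e^{-G})$ dominates a nonnegative term plus an exact term. Testing this against the unbounded weight $x_i$ recovers the lost factor (Lemma \ref{identity}).
\item At a node there is no single model to compare with. Every product of two cusps with coefficients $b_1,b_2$ and $2/b_1+2/b_2=\sigma$ solves the equation, and this family is not compact. We use no model there. Instead we prove that the solution is invariant under the local torus up to a negligible error, and then apply a gradient estimate for Hessian metrics. The main step is a sublinear bound for the logarithm of the volume ratio (Proposition \ref{sublinear}).
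\end{enumerate}
The auxiliary Monge--Amp\`ere equations and the estimates of Section 3 adapt those of \cite{CC1}; see also \cite{L1}. Centred sections are due to Caffarelli \cite{Ca}. The Bochner argument of Section 6.5 is of the kind introduced by Li and Jia for affine Bernstein problems \cite{LJ}.

\subsection{Conventions}
We take $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\Ric=-dd^c\log\det$. The scalar curvature is $\tr_\om\Ric$, and $\Delta=\tr_\om dd^c$. Norms refer to $\om$ unless they carry a subscript. Global potentials are normalized by $\sup u=0$. We write $N=\tr_{\om_P}\om$, so that
\[
(\tr_\om\om_P)\,\om^2=2\om\wedge\om_P=N\om_P^2 .
\]

\subsection{Organization}
Section 2 collects background material, and Section 3 contains two a priori estimates. We construct the metric in Section 4. Section 5 treats the smooth part of $D$ and Section 6 treats the nodes. The corollaries are proved in Section 7.

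\section{Background knowledge}

\subsection{Background metric}
We choose the Hermitian metrics so that near each node $x_i=-\log|z_i|^2$ for local coordinates $z_i$. Put $\Theta_i=dd^cx_i$ and $\Theta=\sum\Theta_i$; these forms extend smoothly to $X$. Since $K_X+D$ is ample on the curve $D$, we can choose $dV$ so that $\chi|_{D_i}>0$ for all $i$. We have
\[
-dd^ct_i=x_i^{-2}dx_i\wedge d^cx_i-x_i^{-1}\Theta_i .
\]
After adding a large constant to each $x_i$, the form $\om_P$ is K\"ahler, $-\tau\in\mathcal E^1$, and $\om_P^2\asymp e^{-2\tau}\mu$. Moreover, for some $\delta>0$ and $R$,
\begin{equation}\label{chiP}
\chi_P:=\chi-2dd^c\tau\ge\delta\om_P\quad\text{on }\{x\ge R\}.
\end{equation}

\subsection{Quasi coordinates}
Near a point $p$ close to $D$, replace each coordinate $z_i$ defining a branch of $D$ by $w_i=-\log z_i/x_i(p)$, on the local universal cover. A \emph{chart} is a ball of fixed radius about $p$ in these coordinates. In a chart, $\om_P$ is uniformly equivalent to the Euclidean metric and has bounded derivatives. Functions are periodic in $\operatorname{Im}w_i$ with period $2\pi/x_i(p)$. Lebesgue measure on the chart corresponds to $\prod x_i(p)\,\om_P^2$ on its image, up to bounded factors.

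We integrate by parts on $X\setminus D$ using cut-off functions of $\tau/n$. Their first and second $\om_P$-derivatives are $O(1/n)$.

\subsection{Basic inequalities}
We use the following facts; see \cite{GZ,BBEGZ,DK}.
\begin{enumerate}
\item[(P1)] If $I(u),I(v),I(w)\le A$, then $\int(-u)\,\om_v\wedge\om_w$ and $\int d(u-v)\wedge d^c(u-v)\wedge\om_v$ are at most $C(A)$. If $u$ is bounded, $I(v)\le A$ and $\om_u^2\le A(\om_v^2+\om_0^2)$, then $I(u)\le C(A)$.
\item[(P2)] If $I(u)\le A$, then $\int e^{-\gamma u}dV\le C(A,\gamma)$ for every $\gamma>0$.
\item[(P3)] (Ko\l odziej) $\|u\|_\infty$ is bounded in terms of $\|\om_u^2/dV\|_{L^2}$.
\item[(P4)] (Skoda) Let plurisubharmonic functions $u_j$ converge to $u$ in $L^1_{loc}$. If the Lelong numbers of $u$ are less than $1/\gamma$, then $e^{-\gamma u_j}$ is bounded in $L^1_{loc}$. Here $\log|z_1|^2$ has Lelong number one.
\end{enumerate}

\subsection{The slope inequality}

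\begin{lem}\label{slope}
If $\mathcal M$ is coercive, then $c_i>0$.
\end{lem}
\begin{proof}
For small $\eps>0$ let $u_T=\eps\log(e^{-x_i}+e^{-T})$ and $y=\eps/(1+e^{x_i-T})$. Then
\[
\om_{u_T}=\om_0-y\Theta_i-y'\,dx_i\wedge d^cx_i>0,\qquad \partial_Tu_T=y-\eps .
\]
Since $\om_{u_T}^2\le C\mu$, the first term of $\mathcal M(u_T)$ is bounded above. Put $A=\alpha\cdot D_i$. As $T\to\infty$, the $T$-derivative of the other two terms tends to
\[
2\int_0^\eps(y-\eps)\big(\kappa_iA-\sigma(A-yD_i^2)\big)dy=c_iA\eps^2+O(\eps^3).
\]
Also $I(u_T)/T\to2A\eps^2+O(\eps^3)$. Hence $c_i\ge2\delta$.
\end{proof}

\section{Two a priori estimates}

\subsection{Integral estimate for the trace}

\begin{lem}\label{Lq}
Let $\om^2=e^{F'}\om_P^2$ on an open subset of $X\setminus D$. Let $H$ be a smooth function with
\[
\Delta H\le C_0-\delta\tr_\om\om_P,\qquad \Delta_P(H-F')\le C_0(1+N).
\]
Given $q\ge1$ and $b\ge0$, there are $A\ge q+1$ and $C$, depending only on $q,b,\delta,C_0$ and $\om_P$, such that $Y=e^{-qAH}N^{q+1}$ satisfies
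\[
\int\eta^2Y\om_P^2\le C\int\eta^2e^{(q+1)F'-qAH}\om_P^2+C\int\big(|\nabla\eta|_P^2-b^2\eta^2\big)_+Y\om_P^2
\]
for all compactly supported Lipschitz functions $\eta$.
\end{lem}
\begin{proof}
Let $U=e^{-AH}N$ and $dm=U^q\om^2$. By the Aubin--Yau inequality and $4/N\le\tr_\om\om_P$,
\begin{equation}\label{AY}
\Delta\log U\ge(A\delta-B)\tr_\om\om_P-AC_0+N^{-1}\Delta_PF',
\end{equation}
where $B$ depends on the curvature of $\om_P$. On the left side,
\[
\int\eta^2\Delta\log U\,dm\le-\frac q2\int\eta^2|\nabla\log U|^2dm+2\int|\nabla\eta|^2dm .
\]
For the last term of \eqref{AY} put $H_1=AH-F'$. Then $(A-1)\Delta_PF'\ge\Delta_PH_1-AC_0(1+N)$, and $N^{-1}dm=U^{q-1}e^{-H_1}\om_P^2$. Integrate by parts, complete the square in $\nabla H_1$, and use $|\cdot|_P^2\le N|\cdot|^2$. This gives
\[
\int\eta^2N^{-1}\Delta_PH_1\,dm\ge-\int\Big(\frac{q^2}2\eta^2|\nabla\log U|^2+2|\nabla\eta|^2\Big)dm .
\]
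For $A\ge q+1$ the terms in $\nabla\log U$ can be dropped. Since $\tr_\om\om_P\,dm=Y\om_P^2$, we obtain
\[
(A\delta-B-C_0)\int\eta^2Y\om_P^2\le(A+2)C_0\int\eta^2dm+4\int|\nabla\eta|_P^2Y\om_P^2 .
\]
Take $A\delta\ge B+C_0+4b^2+1$ and apply Young's inequality to $N^qe^{F'}$.
\end{proof}

\subsection{High order estimate}
Without the polynomial dependence, the next lemma is a local est0imate of \cite[Section 6]{CC1}. We need that dependence at the nodes.

\begin{lem}\label{local}
There is $q_0$ with the following property. Let $\om$ be a K\"ahler metric of constant scalar curvature $-\sigma$ on the unit ball of $\mathbb C^2$, with $|\sigma|\le\sigma_0$. Suppose that the matrix of $\om$ and its inverse have $L^{q_0}$ norm at most $\Lambda\ge2$. Then on the ball of radius $1/2$ we have $\om\ge\Lambda^{-n_0}\om_{Euc}$ and $|D^k\om|\le\Lambda^{n_k}$, where $n_k$ depends only on $k$ and $\sigma_0$.
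\end{lem}
\begin{proof}
From line to line we replace $\Lambda$ by fixed powers of itself, and we shrink the ball. It suffices to work on balls of radius $\Lambda^{-1}$. So after rescaling we may assume $\om=dd^c\Phi$ with $|\Phi|\le1$. Put $f=\log\det\Phi_{i\bar j}$, $g=f-\sigma\Phi/2$ and $\mathcal T=\tr_\om\om_{Euc}$. Then
\[
\Delta g=0,\qquad \Ric=-dd^cg-\tfrac\sigma2\om .
\]

The operator $e^f\Delta$ has divergence form, and its coefficient matrix has the same eigenvalues as $\Phi_{i\bar j}$. For large $q_0$, Moser iteration \cite{Tr} therefore gives
\begin{equation}\label{moser}
u\ge0,\quad\Delta u\ge-\Lambda(1+\mathcal T)u\quad\Longrightarrow\quad\sup u\le\Lambda\|u\|_{L^1}.
\end{equation}
The constant is polynomial because the powers of $\Lambda$ lost in successive steps have summable exponents. Taking $u=e^{\pm g}$ gives $|g|\le\log\Lambda$.

Let $\Gamma$ be the Christoffel tensor. The Bochner formula gives
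\[
\Delta\big(e^{g/2}|\nabla g|^2\big)\ge e^{g/2}\big(|dd^cg|^2-C|\nabla g|^2\big),\qquad \Delta\mathcal T\ge-C|\Ric|\,\mathcal T .
\]
So \eqref{moser} applies to $\Lambda e^{g/2}|\nabla g|^2+\mathcal T$. Its $L^1$ norm is bounded by Caccioppoli's inequality for $g$. Hence $\Lambda^{-1}\om_{Euc}\le\om\le\Lambda\om_{Euc}$ and $|\nabla g|\le\Lambda$.

Now we have the standard inequalities
\begin{align*}
\Delta|\Gamma|^2&\ge|\nabla\Gamma|^2+|\Rm|^2-C|\Ric||\Gamma|^2-C|\nabla\Ric||\Gamma|,\\
\Delta|\Ric|^2&\ge|\nabla\Ric|^2-C|\Rm||\Ric|^2,\\
\Delta\mathcal T&\ge\Lambda^{-1}|\Gamma|^2-\Lambda|\Ric|,\qquad|\nabla\mathcal T|\le\Lambda|\Gamma|,\\
\Delta|\nabla g|^2&\ge\tfrac12\big(|\nabla\nabla g|^2+|\Ric|^2\big)-\Lambda .
\end{align*}
Let $A$ be a large power of $\Lambda$, and put $Q_1=(A+\mathcal T)|\Gamma|^2$ and $Q_2=(A+|\nabla g|^2)|\Ric|^2$. By Cauchy--Schwarz,
\begin{align*}
\Delta Q_1&\ge|\Rm|^2+\Lambda^{-1}|\Gamma|^4-\Lambda\big(|\Ric||\Gamma|^2+|\nabla\Ric||\Gamma|\big),\\
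\Delta Q_2&\ge|\nabla\Ric|^2+\tfrac14|\Ric|^4-\Lambda|\Rm|^2-\Lambda .
\end{align*}
Thus $Q=\Lambda Q_1+Q_2$ satisfies $\Delta Q\ge\Lambda^{-1}Q^2-\Lambda$. The maximum principle with a Euclidean cut-off gives $|\Gamma|\le\Lambda$.

On balls of radius $\Lambda^{-1}$, after a linear change of coordinates, $\om$ is therefore Lipschitz-close to the Euclidean metric. Schauder estimates for $\Delta f=\sigma$ and $\det\Phi_{i\bar j}=e^f$ finish the proof.
\end{proof}

\section{Existence on the complement of the divisor}

From now on $\mathcal M$ is coercive and all $\kappa_i>0$.

\begin{prop}\label{core}
There is $\varphi\in\mathcal E^1\cap C^\infty(X\setminus D)$ such that $\om=\om_0+dd^c\varphi$ is a K\"ahler metric of scalar curvature $-\sigma$ on $X\setminus D$. The functions $f=\log(\om^2/\mu)$ and $F=f+2\tau$ satisfy:
\begin{enumerate}
\item[(a)] $|f|+|\varphi|\le\eps x+C_\eps$ for every $\eps>0$;
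\item[(b)] $F\ge-C$;
\item[(c)] $\int\big(|F|\,\om\wedge\om_P+|\varphi|\,\om_P^2+d\varphi\wedge d^c\varphi\wedge\om_P\big)<\infty$;
\item[(d)] for every $q$ there are $A,C$ such that $\|e^{-AF}N\|_{L^q}\le C$ in every chart.
\end{enumerate}
\end{prop}

\subsection{Approximation by orbifolds}
We use the theorem of Chen--Cheng \cite{CC1,CC2} and the minimizing property of \cite{BB} in the following form: \emph{on a compact K\"ahler orbifold with coercive K-energy there is a cscK metric, and it minimizes the K-energy.} These papers treat manifolds. Their arguments consist of local computations, integration by parts, the maximum principle, Yau's theorem, the $\alpha$-invariant and Chen's geodesics, so they apply unchanged in orbifold charts. The short proof in \cite{L2} makes this easy to check.

Let $\beta=1/m$ and give $X$ the orbifold structure with isotropy $\mathbb Z/m$ along each $D_i$. Up to a constant, its K-energy $\mathcal M_\beta$ is obtained from $\mathcal M$ by replacing $\mu,\chi,\sigma$ with
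\[
\mu_\beta=e^{-\beta x}\mu,\qquad\chi_\beta=\chi-\beta\Theta,\qquad\sigma_\beta=2[\chi_\beta]\cdot\alpha/\alpha^2 .
\]
Since $\mu_\beta\le\mu$, we have $\mathcal M_\beta\ge\mathcal M-C\beta(1+I)$. So for small $\beta$ the $\mathcal M_\beta$ are uniformly coercive, and there are cscK orbifold metrics $\om_\beta=\om_0+dd^c\varphi_\beta$. The function $f_\beta=\log(\om_\beta^2/\mu_\beta)$ is smooth on the orbifold, and
\begin{equation}\label{eqbeta}
\Delta_\beta f_\beta=\sigma_\beta-\tr_{\om_\beta}\chi_\beta .
\end{equation}

Comparison with the orbifold potentials $\eps\sum|s_i|^{2\beta}$, as $\eps\to0$, gives $\mathcal M_\beta(\varphi_\beta)\le\mathcal M_\beta(0)\le C$. Put $F_\beta=f_\beta+2\tau$. Coercivity, (P1) and the bound $\om_\beta^2\le Ce^{F_\beta}\om_P^2$ now give
\begin{equation}\label{entropy}
I(\varphi_\beta)+\int|F_\beta|\,\om_\beta^2\le C .
\end{equation}
All constants in this section are independent of $\beta$.

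\subsection{Zero order estimate}

\begin{lem}\label{C0}
For every $\eps>0$ we have $|f_\beta|+|\varphi_\beta|\le\eps x+C_\eps$.
\end{lem}
\begin{proof}
Fix $k$ with $(k-1)\om_0\ge\chi_\beta$, and $L$ with $2\sqrt L>2k-\sigma_\beta$. By \eqref{entropy}, the set $B=\{F_\beta\ge K\}\cup\{\varphi_\beta\le-K\}$ has $\om_\beta^2$-measure at most $C/K$. For large $K$, Yau's theorem gives an orbifold potential $\Psi$ with $\om_\Psi^2\ge L\om_\beta^2$ on $B$ and $\om_\Psi^2\le(L+1)\om_\beta^2$ everywhere. By (P1), $I(\Psi)\le C$. On $B$,
\[
\Delta_\beta(f_\beta-k\varphi_\beta+\Psi)\ge\sigma_\beta-2k+\tr_{\om_\beta}\om_\Psi>0 .
\]
So the maximum of $f_\beta-k\varphi_\beta+\Psi$ is attained outside $B$, and $f_\beta\le C-\Psi$.

Let $u$ be $\varphi_\beta$ or $\Psi$. Then $\om_u^2\le Ce^{x-\Psi}dV$. Solve $\om_\rho^2=h\,dV$ on $X$, with $h$ smooth and comparable to $e^{-\Psi-u/\eps}$. By (P2) and (P3), the comparison constants and $\|\rho\|_\infty$ are bounded in terms of $\eps$. For small $\eps$, at a minimum of $u+\eps x-\rho/2$ we have $\om_u\ge\om_\rho/2$. Thus $e^{-u/\eps}\le C_\eps e^x$ at that point. Therefore $u\ge-\eps x-C_\eps$ everywhere. This bounds $\varphi_\beta$ from below and $f_\beta$ from above.

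Finally let
\begin{equation}\label{H}
H=F_\beta+k(\varphi_\beta+\tau+\eps x).
\end{equation}
For a large fixed $k$ and all small $\eps$, equation \eqref{eqbeta} gives $\Delta_\beta H\le C-\tr_{\om_\beta}\om_P$. At a minimum of $H$ we get $\om_\beta^2\ge C^{-1}\om_P^2$, so $F_\beta\ge-C$ there. Hence $H\ge-C_\eps$, which gives the lower bound for $f_\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Apply Lemma \ref{Lq} to $\om_\beta$, with $H$ as in \eqref{H} and $\eta\nearrow1$. The limit in $\eta$ is justified because $\tr_{\om_P}\om_\beta$ is bounded for fixed $\beta$. The exponent $A$ does not depend on $\eps$. So Lemma \ref{C0} gives
\begin{equation}\label{weighted}
\int e^{-\eps x}(\tr_{\om_P}\om_\beta)^q\om_P^2\le C_{\eps,q}\qquad\text{for all }\eps>0,\ q\ge1 .
\end{equation}
By Lemma \ref{local}, a subsequence of $\varphi_\beta$ converges in $C^\infty_{loc}(X\setminus D)$ to a function $\varphi$. It lies in $\mathcal E^1$ by \eqref{entropy}, defines a cscK metric, and satisfies (a) and \eqref{weighted}.

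The function $F_\beta$ tends to $+\infty$ along $D$. By \eqref{chiP}, $\Delta_\beta F_\beta\le C-\frac\delta2\tr_{\om_\beta}\om_P$ on $\{x\ge R\}$. The minimum principle gives $F_\beta\ge-C$, hence (b).

Test \eqref{eqbeta} against $-\tau-\varphi_\beta$. By (P1),
\[
\int f_\beta\,(\om_P-\om_\beta)\wedge\om_\beta=-\int(\tau+\varphi_\beta)\Big(\frac{\sigma_\beta}2\om_\beta^2-\chi_\beta\wedge\om_\beta\Big)=O(1).
\]
With \eqref{entropy} and (P1), this gives $\int F_\beta\,\om_P\wedge\om_\beta\le C$. Fatou's lemma bounds the first term in (c). The other two are finite by (P1).

For (d), apply Lemma \ref{Lq} to $\om$ on $\{x>R\}$ with $H=F+\eps x$. For the chart centred at $p$, use
\[
\eta=\prod_ix_i(p)^{1/2}e^{-|t_i-t_i(p)|},
\]
cut off near $\{x=R\}$. Then $|\nabla\eta|_P\le C\eta$ away from the cut-off, $\eta\le C$ on its support, and $\int\eta^2\om_P^2\le C$. The cut-off near $D$ contributes nothing in the limit, by \eqref{weighted}. By (b) we have $e^{(q+1)F'-qAH}\le C$. Hence $\int\eta^2Y\om_P^2\le C$, uniformly in $p$ and $\eps$. Let $\eps\to0$.
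\end{proof}

\section{Asymptotic behaviour along the smooth part of the divisor}

Fix a component $D_1$. Write $\kappa=\kappa_1$, $c=c_1$, $a=2/c$ and $x'=1+\sum_{j\ne1}x_j$. Let $\om_{D_1}=\om_0|_{D_1}+dd^c\psi_1$ be the hyperbolic metric on $D_1^\circ$. Let $p$ be a smooth retraction onto $D_1$ which is the coordinate projection near each node. Put $\psi=p^*\psi_1-at_1$ and $\om_c=ax_1^{-2}dx_1\wedge d^cx_1$. On $\{x_1\ge R_0\}$, for large $R_0$, we have
\[
\om_\psi=p^*\om_{D_1}+\om_c+O(x_1^{-1}),\qquad\chi_\psi:=-\Ric\om_\psi=\kappa\,p^*\om_{D_1}+c\,\om_c+O(x_1^{-1}).
\]
The errors and their derivatives are measured by $\om_P$, uniformly up to the nodes. By Lemma \ref{slope}, the closed forms $\om_\psi$, $\chi_\psi$ and $\chi'=\sigma\om_\psi-\chi_\psi$ are all comparable to $\om_P$ there. Put
\[
v=\varphi-\psi,\qquad G=\log(\om^2/\om_\psi^2)=F+O(1),
\]
so that $\Delta G=\sigma-\tr_\om\chi_\psi$.

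\begin{prop}\label{side}
For every $R$, the function $v$ is bounded on $\{x_1\ge2R_0,\ x'\le R\}$, and $\om\asymp\om_P$ there. On this set $\om-\om_\psi$ tends to zero with all covariant derivatives as $x_1\to\infty$.
\end{prop}

\subsection{A weighted identity}
Let $\mathsf h$ and $\mathsf n$ be the endomorphisms defined by $\om$ and $\chi_\psi$ with respect to $\om_\psi$. Let $h_1,h_2$ be the eigenvalues of $\mathsf h$, and put
\[
\mathcal D=\tr\big(\mathsf n(\mathsf h+\mathsf h^{-1}-2)\big)\asymp\sum_j(h_j-1)^2/h_j .
\]

\begin{lem}\label{identity}
We have
\begin{equation}\label{defect}
\int_{\{x_1\ge R_0\}}x_1\big(\mathcal D+|(h_1-1)(h_2-1)|\big)\om_\psi^2<\infty .
\end{equation}
Moreover $\|v\|_{L^2}\le C\sqrt{x'}$ and $v\le C\sqrt{x'}$ in every chart.
\end{lem}
\begin{proof}
Let $\Omega=dd^cv$. We use $\Delta e^{-G}\ge-e^{-G}\Delta G$, the estimate $\tr\mathsf n=\sigma+O(x_1^{-1})$, and the two-dimensional identity
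\[
\tr\big(\mathsf n(\mathsf h-1)\big)\om_\psi^2=2\big((\tr\mathsf n)\om_\psi-\chi_\psi\big)\wedge\Omega .
\]
They give
\begin{align}
2dd^cG\wedge\om&=\sigma\Omega^2+2\chi'\wedge\Omega+O(x_1^{-1})\,\om_P^2,\label{id1}\\
2dd^ce^{-G}\wedge\om&\ge\mathcal D\om_\psi^2-2\chi'\wedge\Omega+O(x_1^{-1})(\om+\om_P)\wedge\om_P.\label{id2}
\end{align}

Fix a smooth probability density $\varrho_0$ supported in $(R_0,R_0+1)$. Let $\varrho$ be any smooth probability density with compact support in $(R_0+1,\infty)$. Define $\rho=\rho(x_1)$ by $\rho''=\varrho_0-\varrho$ and $\rho=0$ for $x_1\le R_0$. Then $\rho$ is bounded, $0\le\rho\le x_1$, and
\[
dd^c\rho=-\gamma+O(\om_P),\qquad\gamma=\varrho(x_1)\,dx_1\wedge d^cx_1\ge0 .
\]
Here and below the constants do not depend on $\varrho$.

Proposition \ref{core}(b),(c) justifies the following integrations by parts, with Fatou's lemma for the term $\mathcal D$. From $\int dd^c\rho\wedge\om=0$ we get $\int\gamma\wedge\om\le C$. Since $G\ge-C$, both $\int G\,dd^c\rho\wedge\om$ and $\int e^{-G}dd^c\rho\wedge\om$ are at most $C$. So \eqref{id1} and \eqref{id2} give
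\[
\sigma Z+2W\le C,\qquad\int\rho\,\mathcal D\om_\psi^2-2W\le C,
\]
where
\begin{align*}
Z&=\int\rho\,\Omega^2=\int dv\wedge d^cv\wedge\gamma+O(1),\\
W&=\int\rho\,\chi'\wedge\Omega=-\int v\,\gamma\wedge\chi'+O(1).
\end{align*}
In particular $Z\ge-C$. It follows that $Z$, $W$ and $\int\rho\,\mathcal D\om_\psi^2$ are all bounded. Now $\Omega^2=(h_1-1)(h_2-1)\om_\psi^2$, and the negative part of $(h_1-1)(h_2-1)$ is at most $C\mathcal D$. Moving the support of $\varrho$ to infinity proves \eqref{defect}.

The level sets of $x_1$ are circle bundles over $D_1^\circ$. Give them the metrics induced by $p^*\om_{D_1}+dx_1\wedge d^cx_1$. They are uniformly quasi-isometric, have finite volume, and satisfy a Poincar\'e inequality. Since $\varrho$ is arbitrary, the bound on $Z$ controls the $L^2$ norm of the horizontal derivative of $v$ on almost every level set. The bound on $W$ controls a weighted mean of $v$ on it. The squared $L^2$ norm of the derivative along the circles is integrable in $x_1$, by Proposition \ref{core}(c). Hence
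\[
R\int_{\{R\le x_1\le2R\}}v^2\om_P^2\le C\qquad\text{for all }R\ge R_0+1 .
\]
The image of a chart has measure comparable to $1/x'$ in this integral. This gives the $L^2$ bound. The upper bound follows from $\Delta_\psi v\ge-2$.
\end{proof}

\begin{lem}\label{bad}
Let $B_K$ be the set of points of $\{x_1\ge2R_0\}$ where $G\ge K$ or $v\le-K\sqrt{x'}$. Then $\int_{B_K}x_1\om^2\to0$ as $K\to\infty$.
\end{lem}
\begin{proof}
It suffices to show that the integral is finite for one $K$. We have $e^G=(h_1-1)(h_2-1)+h_1+h_2-1$. So $e^G\le C(\mathcal D+|(h_1-1)(h_2-1)|)$ where $G$ is large, and \eqref{defect} applies there.

On the rest of $B_K$ we have $\om^2\le C\om_\psi^2$. In a chart, split $\Delta_\psi v=h_1+h_2-2$ into the part where its absolute value is at most $1$ and a remainder. The remainder is $O(\mathcal D)$. Its $L^1$ norm is also $O(\sqrt{x'})$, because $\Delta_\psi v\ge-2$. Let $v''$ be the Green potential of the remainder. Then $\|v''\|_{L^1}\le C\int\mathcal D$, and $|v-v''|\le C\sqrt{x'}$ on a smaller ball. For large $K$, the set $\{v\le-K\sqrt{x'}\}$ therefore has measure at most $C\int\mathcal D$ in that ball. Sum over the charts and use \eqref{defect}.
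\end{proof}

\subsection{Estimate of the volume ratio}

\begin{proof}[Proof of Proposition \ref{side}]
We first show that $e^G$ is bounded in $L^q$, for every $q$, in all charts with $x'\le R$. Fix a large $k$ and a small $\eps_0$. Take $\eps\in(0,1)$ with $q\eps\,\alpha\cdot D_1<1$, and $L$ with $\eps\sqrt L>k$. By Lemma \ref{bad} we can choose $K$ with $L\int_{B_K}x_1\om^2<\alpha^2/4$. For small $\eta>0$ consider
\[
Q_0=G-k(v+\eps_0x')-\eta x_1\qquad\text{on }\{x_1\ge2R_0\}.
\]
By Proposition \ref{core}(a), $Q_0\le C$ on the boundary, and $Q_0\le0$ outside a compact set $\mathcal K_\eta\subset X\setminus D$. Also $Q_0\le C$ outside $B_K$, uniformly in $\eta$.

Choose a cut-off function $b$ with compact support in $X\setminus D$, equal to $1$ on $B_K\cap\mathcal K_\eta$, such that $L\int bx_1\om^2\le\alpha^2/2$. Solve $\om_\Psi^2=Lb\,\om^2+b_0\om_0^2$ on $X$, with a constant $b_0\in[\frac12,1]$. On $B_K\cap\mathcal K_\eta$,
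\[
\Delta(Q_0+\eps\Psi)\ge\sigma-2k+\eps\tr_\om\om_\Psi>0 .
\]
Thus $Q_0+\eps\Psi\le C$. With the upper bound for $v$, we get
\begin{equation}\label{Gbound}
G\le Cx'+\eta x_1-\eps\Psi,
\end{equation}
where $C$ does not depend on $\eta$.

By (P1), $I(\Psi)\le C$. The Poincar\'e--Lelong formula gives
\[
\int_{D_1}(-\Psi)(\om_\Psi+\om_0)=\int x_1(\om_\Psi^2-\om_0^2)+\int(-\Psi)\,\Theta_1\wedge(\om_\Psi+\om_0)\le C .
\]
So the restrictions $\Psi|_{D_1}$ lie in a compact family of $\om_0$-subharmonic functions.

We claim that $e^{-q\eps\Psi}$ is bounded in $L^1$ on the charts in question, uniformly in $\eta$. For bounded $x_1$ this is (P2). Otherwise take any sequence of such functions $\Psi$, and of charts with $x_1\to\infty$. The average of $\Psi$ over a normal circle is at least its value on $D_1$, up to $o(1)$. So a subsequence converges in $L^1_{loc}$ to a quasi-plurisubharmonic function independent of $\operatorname{Im}w_1$. This limit dominates a limit of the $\Psi|_{D_1}$. Its Lelong numbers are therefore at most $\alpha\cdot D_1$, and (P4) proves the claim. Letting $\eta\to0$ in \eqref{Gbound}, we obtain $\|e^G\|_{L^q}\le C$.

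By Proposition \ref{core}(b),(d), both $N$ and $\tr_\om\om_P$ are now bounded in every $L^q$. Lemma \ref{local} gives $\om\asymp\om_P$ and bounds all derivatives of $\om$. The $L^2$ bound for $v$ becomes a uniform bound. Finally, \eqref{defect} shows that the integral of $\mathcal D$ over these charts tends to zero as $x_1\to\infty$. Interpolation gives the convergence.
\end{proof}

\section{Estimates at a node}

Fix a node of $D_1\cap D_2$, and its neighbourhood $\mathcal Q=\{x_1,x_2\ge R_1\}$ for a large $R_1$. Use the coordinates $\zeta_i=-\log z_i$, so that $x_i=2\operatorname{Re}\zeta_i$. Write $\om=dd^c\Phi$, where $\Phi-\varphi$ is smooth across $D$. In this section
\[
f=\log\det\Phi_{i\bar j},\qquad F=f+2t_1+2t_2,\qquad\om_*=-dd^c(t_1+t_2).
\]
This changes $f$ and $F$ by bounded functions. We have $\om^2=e^F\om_*^2$ and
\begin{equation}\label{corner}
\Delta f=\sigma,\qquad\Delta F=\sigma-2\tr_\om\om_* .
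\end{equation}

\subsection{Linear bounds}

\begin{lem}\label{linear}
Let $a_i'=\max(a_i,4/\sigma)$ and $\Phi_0=-a_1't_1-a_2't_2$. On $\mathcal Q$,
\[
\Phi_0-C\le\Phi\le C-\max(a_1t_1,a_2t_2),\qquad-C\le F\le\frac\sigma2(\Phi-\Phi_0)+C .
\]
\end{lem}
\begin{proof}
By Proposition \ref{side}, $\Phi=-a_1t_1+O(1)$ and $F=O(1)$ on $\{x_2=R_1\}$, and symmetrically on $\{x_1=R_1\}$. The upper bound for $\Phi$ follows from the maximum principle on coordinate discs.

The function $g=f-\sigma\Phi/2$ is harmonic. Put $\gamma_i=\sigma a_i'/2-2\ge0$. Then $g-\gamma_1t_1-\gamma_2t_2$ is subharmonic, bounded above on $\partial\mathcal Q$, and $o(x_1+x_2)$ at infinity. The $x_i$ are harmonic, so it is bounded above. This is the upper bound for $F$.

At an interior minimum of $\Phi-\Phi_0+\eps(x_1+x_2)$ we have $e^F\ge a_1'a_2'$. So $\Phi-\Phi_0\ge-C$ at that point. Let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
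Combine Lemma \ref{slope}, Propositions \ref{core} and \ref{side}, and Lemma \ref{linear}.
\end{proof}

From now on we assume \eqref{cond}. It says exactly that $a_i'=a_i$. Hence $|\Phi-\Phi_0|+|F|\le C\min(t_1,t_2)$. Our next goal is the following improvement.

\begin{prop}\label{sublinear}
$F/\min(t_1,t_2)\to0$ as $\min(t_1,t_2)\to\infty$.
\end{prop}

Fix $p_0\in\mathcal Q$ with $T=\min t_i(p_0)$ large. Write $|t-t(p)|=\max_i|t_i-t_i(p)|$. On the box $\{|t-t(p_0)|\le T/2\}$ we have
\begin{equation}\label{box}
-C\le F\le CT,\qquad\osc\Phi\le CT,\qquad x_i\ge e^{T/2}.
\end{equation}
All points considered in Sections 6.2--6.4 satisfy $|t-t(p_0)|\le T/3$.

For a plurisubharmonic function $u$, let $u^*$ and $\bar u$ be its maximum and its mean over the tori $\{x_1,x_2\text{ fixed}\}$. Both are convex in $(x_1,x_2)$. By \eqref{box}, $\Phi^*$ and $\bar\Phi$ are $CT$-Lipschitz in $(t_1,t_2)$.

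\subsection{Almost invariance of the potential}

\begin{lem}\label{periodic}
Let $u$ be continuous and plurisubharmonic on $B(q,10\epsilon)+\sqrt{-1}\,\mathbb R^2\subset\mathbb C^2$. Suppose that $u$ is invariant under a lattice in $\sqrt{-1}\,\mathbb R^2$ with a fundamental domain of diameter at most $\epsilon$, and that $u^*$ is $P$-Lipschitz. If $\{u\le b\}\cap B(q,\epsilon)$ has volume at least $e^{-M}\epsilon^4$, with $M\ge1$, then $u^*(q)\le b+CPM\epsilon$.
\end{lem}
\begin{proof}
Choose $q'$ within $\epsilon$ of $q$ with $u(q')=u^*(q)$. The function $w=(u-u^*(q))/(P\epsilon)-10$ is nonpositive on $B(q',8\epsilon)$, and $w(q')=-10$. By (P4) and compactness, $\int_{B(q',2\epsilon)}e^{-\gamma w}\le C\epsilon^4$ for a universal $\gamma>0$. Apply Chebyshev's inequality.
\end{proof}

By Proposition \ref{core}(d) and \eqref{box}, $\|N\|_{L^5}\le e^{CT}$ in each chart. So $\Phi$ is $e^{CT}$-Lipschitz there. Apply Lemma \ref{periodic} with $\epsilon=Ce^{-T/2}$, $P=M=CT$ and $b=\Phi(q)+\epsilon$. This gives
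\begin{equation}\label{close}
|\Phi-\bar\Phi|\le e^{-T/4}.
\end{equation}

\begin{lem}\label{mass}
Fix $\eps\in(0,1)$. For large $T$, the set $E=\{F>\eps T\}$ has $\om^2$-measure at most $e^{-\eps T/10}$ in each chart.
\end{lem}
\begin{proof}
By the Chern--Levine--Nirenberg inequality, $\int\om\wedge\om_*\le CT$ and $\int\om^2\le CT^2$ in a chart. Testing \eqref{corner} against $F$ times a cut-off gives $\int|\nabla F|^2\om^2\le CT^3$. So, with Lebesgue measure, $u=e^{F/2}$ satisfies
\[
\int u^2\le CT^2,\qquad\int|\nabla u|_\om^2\le CT^3 .
\]

Divide each coordinate plane into squares of side $r=e^{-\eps T/8}$. Let $A_i$ be the operator of averaging over these squares in the variable $w_i$. For such a square $S$, with the other variable fixed, \eqref{close} gives
\[
\int_S\Phi_{w_i\bar w_i}\le C\osc_{3S}\Phi\le CrT .
\]
We also have $|\partial_{w_i}u|^2\le\Phi_{w_i\bar w_i}|\nabla u|_\om^2$. The planar Sobolev inequality now yields
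\[
\int_S|u-A_iu|^2\le C\Big(\int_S|\partial_{w_i}u|\Big)^2\le CrT\int_S|\nabla u|_\om^2 .
\]
The $A_i$ are contractions of $L^2$, so $\|u-A_1A_2u\|_{L^2}^2\le CrT^4$. Moreover $A_1A_2u\le CTr^{-2}$, and $E$ has Lebesgue measure at most $CT^2e^{-\eps T}$. Hence
\[
\int_Eu^2\le CT^4\big(r+r^{-4}e^{-\eps T}\big)\le e^{-\eps T/9}.\qedhere
\]
\end{proof}

\subsection{The size of sections}
Let $\mathcal T(t)$ be the mean of $\tr_\om\om_*$ over the torus above $t=(t_1,t_2)$.

\begin{lem}\label{hardy}
The integral of $\mathcal T\,dt_1dt_2$ over a unit square is uniformly bounded.
\end{lem}
\begin{proof}
Test \eqref{corner} against $\eta^2e^{-F}$ and complete the square in $\nabla F$. This gives
\[
\int\big(2\eta^2-|\nabla\eta|_*^2\big)(\tr_\om\om_*)\,\om_*^2\le\sigma\int\eta^2\om_*^2 .
\]
Since $F\ge-C$, the integral $\int(\tr_\om\om_*)\om_*^2$ is finite. So the inequality holds for all bounded $\om_*$-Lipschitz functions $\eta$ vanishing on $\partial\mathcal Q$.

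For a square centred at $t^0$ take
\[
\eta=\min\Big(K,\ \exp\big(\tfrac12(t_1+t_2)-\tfrac14\|t-t^0\|\big)\Big),
\]
with the Euclidean norm, cut off near $\partial\mathcal Q$. Away from the cut-off, $|\nabla\eta|_*\le\eta$. On the cut-off region, $\tr_\om\om_*$ is bounded by Proposition \ref{side}. Since $\om_*^2$ is a multiple of $e^{-t_1-t_2}dt\,d\theta$, the lemma follows as $K\to\infty$.
\end{proof}

Let $p$ satisfy $|t(p)-t(p_0)|\le T/8$, and let $\xi=(x_1(p),x_2(p))$. Let $\mathcal B$ be the rectangle $\{|t-t(p)|\le T/8\}$ in the $(x_1,x_2)$-plane. Among affine functions $\ell$ with $\ell(\xi)=\bar\Phi(\xi)+1$, choose one minimizing $\int_{\mathcal B}(\ell-\bar\Phi)_+dx_1dx_2$. The convex set
\[
S=\mathcal B\cap\{\bar\Phi<\ell\}
\]
then has centre of mass $\xi$. So $\xi-\frac12(\xi'-\xi)\in\bar S$ whenever $\xi'\in\bar S$. It follows that
\begin{equation}\label{balanced}
0\le\ell-\bar\Phi\le3\quad\text{and}\quad x_i\le3\xi_i\qquad\text{on }\bar S .
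\end{equation}

\begin{lem}\label{section}
On $S$ we have $|t-t(p)|\le CT/\log T$. In particular $\bar\Phi=\ell$ on $\partial S$ for large $T$.
\end{lem}
\begin{proof}
Let $\xi'\in S$ be at $t$-distance $L\ge4$ from $\xi$. By \eqref{balanced} we may assume $\xi_1'=e^{-L}\xi_1$. Parametrize the segment by $\gamma(s)=\xi'+s(\xi-\xi')$. For $0\le d\le1$ put
\[
\gamma_d=(\gamma_1,e^d\gamma_2),\qquad h_d(s)=\bar\Phi(\gamma_d(s))-\ell(\gamma(s)).
\]
The function $h_d$ is convex on $[0,1]$, and $|h_d|\le3+CTd$. Let $r=\log s$ range over $J=[-L,-\log2]$. By convexity,
\[
\int_Js^2h_d''\,dr=\big[sh_d'-h_d\big]_{e^{-L}}^{1/2}\le C(1+Td).
\]

On $J$ we have $dt_1/dr\asymp1$ and $|dt_2/dr|\le1$. So the vector $s\gamma_d'$ has $\om_*$-length bounded below. Jensen's inequality on the tori gives $\mathcal T\ge(Cs^2h_d'')^{-1}$ along $\gamma_d$. By Cauchy--Schwarz,
\[
\int_J\mathcal T\,dr\ge\frac{L^2}{C(1+Td)} .
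\]
The map $(r,d)\mapsto(t_1,t_2)$ is injective with Jacobian comparable to $1$. Its image is covered by $CL$ unit squares. Integrating in $d$ and using Lemma \ref{hardy}, we get $L^2T^{-1}\log T\le CL$.
\end{proof}

\subsection{Sublinear growth of the volume ratio}

\begin{proof}[Proof of Proposition \ref{sublinear}]
Fix $\eps\in(0,1)$. Let $p$ maximize $F-K|t-t(p_0)|$ on the box in \eqref{box}. Here $K$ is a constant so large that $|t(p)-t(p_0)|\le T/8$. Then $F(p_0)\le F(p)$.

Let $S$ be the section at $p$, and use the same letter for the union of tori above it. Put $\tilde F=f+2t_1(p)+2t_2(p)$ and $M=\max(0,\sup_S\tilde F)$. By Lemma \ref{section},
\[
\tilde F=F+o(T)\ \text{ on }S,\qquad M\le F(p)+o(T).
\]
Let $E=\bar S\cap\{\tilde F\ge\eps T\}$.

\emph{An auxiliary function.} Use the coordinates $w_i=\zeta_i/\xi_i$, and put $\mathbf x=w+\bar w$. Masses are taken per unit volume in the imaginary directions. The set $S$ lies in $\{|\mathbf x|<5\}$. It is covered by $O(T^2)$ charts, whose scales differ from those of $w$ by factors $e^{o(T)}$. By Lemma \ref{mass}, $E$ has $\om^2$-mass at most $e^{-\eps T/30}$.

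Modulo the periods, $\{|\mathbf x|<10\}$ is a strictly pseudoconvex domain in $(\mathbb C^*)^2$. By \cite{CKNS} there is a smooth plurisubharmonic function $\Psi$ on it, with zero boundary values, such that
\begin{itemize}
\item $(dd^c\Psi)^2\ge\om^2$ on $E$;
\item $(dd^c\Psi)^2$ has total mass $o(1)$ and density at most $e^{CT}$;
\item the density is $o(1)$ on $\{|\mathbf x|\ge5\}$.
\end{itemize}
We claim that $\Psi\ge-1/5$ for large $T$.

If the convex function $\Psi^*$ takes the value $-m$, then $\Psi$ lies below a convex cone of depth $m$ with zero boundary values. By the comparison principle its mass is at least $m^2/C$. Hence $\Psi^*=o(1)$, and $\Psi^*$ is uniformly Lipschitz on $\{|\mathbf x|<6\}$.

Let $q$ minimize $\Psi-\eta|\mathbf x|^2$, where $\eta=10^{-3}$. If $q$ is on the boundary, the claim follows. Otherwise the density at $q$ is bounded below, so $|\mathbf x(q)|<5$. Let $\epsilon=Ce^{-T/2}$ and
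\[
V=\Psi-\eta|\mathbf x|^2+\eta|w-q|^2 .
\]
Then $dd^cV\le dd^c\Psi$, and $V\ge V(q)+\eta\epsilon^2$ on $\partial B(q,\epsilon)$. We apply the Alexandrov maximum principle as in \cite{Bl}. It gives a set $\Gamma\subset B(q,\epsilon)$ on which $D^2V\ge0$ and $V\le V(q)+\eta\epsilon^2$, such that
\[
(\eta\epsilon)^4\le C\int_\Gamma\det D^2V\le C\int_\Gamma(\det\Psi_{i\bar j})^2\le e^{CT}|\Gamma| .
\]
On $\Gamma$ we have $\Psi\le\Psi(q)+C\epsilon$. Lemma \ref{periodic} gives $\Psi(q)\ge\Psi^*(q)-o(1)=-o(1)$. So $\Psi\ge-100\eta-o(1)$ everywhere, which proves the claim.

\emph{Conclusion.} Let
\[
U=\Phi-\ell+3+e^{-T/4}-\Psi .
\]
By \eqref{close} and \eqref{balanced}, we have $U\ge0$ on $S$, $U\ge3$ on $\partial S$, and $U(p)\le9/4$. On $E$ we have $\Delta\Psi\ge2=\Delta\Phi$. So $\tilde F-\eps T-\frac M3U$ is strictly subharmonic on $E$. It is nonpositive on $\partial S$ and on $S\setminus E$, hence on all of $S$. Evaluating at $p$,
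\[
F(p)\le\eps T+\tfrac34F(p)+o(T).
\]
Therefore $F(p_0)\le5\eps T$ for large $T$.
\end{proof}

\subsection{The invariant problem}
Now let $T=\min(t_1,t_2)$ be a function on $\mathcal Q$. By Propositions \ref{sublinear} and \ref{core}(d), Lemma \ref{local} applies in each chart with $\Lambda=e^{o(T)}$. The periods are $O(e^{-T})$. So $\om-dd^c\bar\Phi$ and all its covariant derivatives are $O(e^{-T/2})$ with respect to $\om$. It therefore suffices to estimate the Hessian metric $\bar\Phi_{ij}dx_idx_j$ on the plane region $\Sigma=\{T\ge T_0\}$, for a large $T_0$.

For the rest of this section, $\nabla$, $\Delta$ and norms are those of this Riemannian surface. We write $f=\log\det\bar\Phi_{ij}$ and $y_i=-\partial\bar\Phi/\partial x_i$. The function $\sigma'=\bar\Phi^{ij}f_{ij}$ equals $\sigma+O(e^{-T/2})$, with all derivatives. Since $\bar\Phi^{ij}u_{ij}=\Delta u+\frac12\langle\nabla f,\nabla u\rangle$ for every $u$,
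\begin{equation}\label{hess}
\Delta f=\sigma'-\tfrac12|\nabla f|^2,\qquad\Delta x_i=-\tfrac12\langle\nabla f,\nabla x_i\rangle,\qquad\Delta y_i=\tfrac12\langle\nabla f,\nabla y_i\rangle .
\end{equation}
Also $f=-2t_1-2t_2+o(T)$ is bounded above and tends to $-\infty$ at infinity in $\Sigma$.

\begin{lem}\label{gradient}
The functions $|\nabla f|$, $|\nabla\log x_i|$ and $|\nabla\log y_i|$ are bounded on $\Sigma$.
\end{lem}
\begin{proof}
Let $w=|\nabla f|^2$, and let $A=\frac12\bar\Phi_{ijk}$ be the cubic form. In an orthonormal frame with $e_1$ along $\nabla f$, we have $A_{111}+A_{122}=\frac12\sqrt w$ and $A_{112}+A_{222}=0$. The Gauss curvature is therefore
\[
K=2A_{112}^2+A_{122}^2-A_{111}A_{122}\ge-w/32 .
\]
By Bochner's formula and \eqref{hess},
\begin{equation}\label{boch}
\tfrac12\Delta w\ge|\nabla^2f|^2-\tfrac12\langle\nabla f,\nabla w\rangle-\tfrac1{32}w^2-C\sqrt w .
\end{equation}

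We know that $w\le e^{o(T)}$, and that $w$ is bounded on $\partial\Sigma$ by Proposition \ref{side}. So for $0<\delta\le1/10$ the function $we^{\delta f}$ attains its maximum. At an interior maximum, $\nabla w=-\delta w\nabla f$. Hence
\[
\nabla^2f(e_1,e_1)=-\tfrac\delta2w,\qquad\nabla^2f(e_2,e_2)=\sigma'-\tfrac{1-\delta}2w .
\]
Insert this in \eqref{boch} and use $\Delta(\log w+\delta f)\le0$. We get
\[
0\ge\Big(\tfrac{(1-\delta)^2}2-\tfrac1{16}\Big)w^2-C(w+1).
\]
So $we^{\delta f}\le C$, uniformly in $\delta$. Letting $\delta\to0$ gives $w\le C$.

Next let $u$ be $\log x_i$, or $\log y_i$ once $y_i$ is known to be positive. Put $v=|\nabla u|^2$. By \eqref{hess}, $\Delta u=-v\mp\frac12\langle\nabla f,\nabla u\rangle$. Using $|\nabla^2u|^2\ge\frac12(\Delta u)^2$ and $K\ge-C$, we find
\[
\tfrac12\Delta v\ge\tfrac18v^2-\langle\nabla u,\nabla v\rangle-|\nabla^2f|^2-C,\qquad\tfrac12\Delta w\ge\tfrac12|\nabla^2f|^2-C .
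\]
Since $|\nabla w|\le C|\nabla^2f|$, the function $Q=v+4w$ satisfies
\[
\tfrac12\Delta Q\ge\tfrac1{16}Q^2-\langle\nabla u,\nabla Q\rangle-C .
\]
If $v\le e^{o(T)}$ and $v$ is bounded on $\partial\Sigma$, the same argument with $Qe^{\delta f}$ gives $v\le C$.

This applies to $u=\log x_i$, and gives $\bar\Phi^{ii}\le Cx_i^2$. Hence $\bar\Phi_{ii}\ge(Cx_i^2)^{-1}$. The function $\bar\Phi$ is convex with logarithmic growth, so $y_i\to0$ as $x_i\to\infty$. Integrating, $y_i\ge(Cx_i)^{-1}$. The argument now applies to $u=\log y_i$ as well, for which $v=\bar\Phi_{ii}/y_i^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Away from the nodes the assertions follow from Proposition \ref{side}. Near a node, Lemma \ref{gradient} gives
\[
\bar\Phi^{ii}\le Cx_i^2,\qquad\bar\Phi_{ii}\le Cy_i^2\le CT^2/x_i^2 .
\]
This is \eqref{two}. In particular $\om$ is complete. Its volume is $\alpha^2$ because $\varphi\in\mathcal E^1$.

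It remains to bound the curvature. Suppose that $|A|$ is unbounded on $\Sigma$. It is bounded wherever $T$ is bounded, and unit balls have bounded size in $t$. So by point selection we can rescale the potential at points $p_j$ so that $|A|(p_j)=1$, and $|A|\le2$ on balls about $p_j$ whose radii tend to infinity.

In normalized affine coordinates the Hessians are then uniformly Lipschitz. Schauder estimates for $\bar\Phi^{ij}f_{ij}=\sigma'$ give a smooth limit, which is a complete Hessian surface with $A\not\equiv0$. By Lemma \ref{gradient} the limit has constant determinant. This contradicts Calabi's theorem \cite{Cal} that a complete Hessian metric of constant determinant comes from a quadratic polynomial.

Thus $|A|\le C$. The same Schauder estimates bound the derivatives of $A$, and hence the curvature of $\om$.
\end{proof}

\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{corJ}]
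For a closed $(1,1)$-form $\theta$, let $\mathcal J_\theta$ be the sum of the last two terms of $\mathcal M$, with $\chi$ replaced by $\theta$ and $\sigma$ by $\sigma_\theta=2[\theta]\cdot\alpha/\alpha^2$. Changing $\theta$ within its class changes $\mathcal J_\theta$ by a bounded amount. Chen \cite{C} proved that $\mathcal J_\theta$ is bounded below when $[\theta]$ and $\sigma_\theta\alpha-[\theta]$ are K\"ahler classes. This applies to $\theta=\chi-\delta\om_0$ for small $\delta>0$. Since $\mathcal J_{\om_0}\ge I/3-C$, we get $\mathcal J_\chi\ge\delta I/3-C$.

By Jensen's inequality, the first term of $\mathcal M$ is at least $-C-2\int\tau\,\om_u^2$. For each $\eps>0$, the function $-\eps^{-1}\sum\log(\lambda+x_i)$ lies in $\mathcal E^1$ once $\lambda$ is large. The standard inequality $\int(-v)\,\om_u^2\le C(I(u)+I(v)+1)$ then gives $\int\tau\,\om_u^2\le C\eps I(u)+C_\eps$. So $\mathcal M$ is coercive. Ampleness gives $\kappa_i>0$.

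Finally, the class $\sigma\alpha-c_1(K_X+D)$ has square $(K_X+D)^2>0$ and positive degree against $\alpha$. As in \cite{CX}, it is therefore K\"ahler when $X$ has no negative curves.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corF}]
Let $k=c_1(K_X+D)$ and $\alpha=k+\lambda\mathsf f$. Since $\mathsf f\cdot D_i=0$, every $\kappa_i$ equals $1$. Since $\mathsf f^2=0$, we have $\sigma=1+k^2/\alpha^2\in(1,2]$. So \eqref{cond} holds, and $\sigma\alpha-k=(\sigma-1)k+\sigma\lambda\mathsf f$ is K\"ahler. Apply Corollary \ref{corJ}.
\end{proof}

\end{document}
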